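\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[Theorem]{Remark}

\newcommand{\Mbar}{\overline{M}}
\newcommand{\Mod}{\mathsf{Mod}}
\newcommand{\lk}{\mathsf{lk}}
\newcommand{\tw}{\mathsf{tw}}
\newcommand{\hT}{\widehat{\mathcal T}}
\newcommand{\FT}{F\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}

\begin{document}

\title{Asphericity of twisted Deligne--Mumford spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Mbar_{g,n}(\ell)$ be the orbifold obtained from the Deligne--Mumford space by taking $\ell$-th roots along the boundary. We prove that its universal cover is a contractible complex manifold for every $\ell\geq 200(3g-2+n)$. The proof applies Tu's Feynman compactification to Teichm\"uller space and closes up the circles at the nodes in stages, none of which changes the homotopy type. As applications, the rational cohomology of $\Mbar_{g,n}$ is the cohomology of the mapping class group modulo $\ell$-th powers of Dehn twists, and $\Mbar_g$ has finite branched covers that are smooth, projective and aspherical.
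\end{abstract}

\section{Introduction}

\paragraph{Twisted Deligne--Mumford spaces.}
Fix $(g,n)$ with $2g-2+n>0$, and put $\xi=3g-3+n$. The orbifold $M_{g,n}$ is a classifying space for the pure mapping class group $\Mod$. The compactification $\Mbar_{g,n}$ is very different: it is simply connected, because every Dehn twist $T_c$ bounds a disk transverse to the boundary.

There is a family of compact orbifolds between these two. A {\sl weight} $\ell$ assigns a positive integer $\ell(c)$ to each curve $c$ and is constant on $\Mod$-orbits. Near a nodal surface, $\Mbar_{g,n}$ has one plumbing coordinate $z_c$ for each pinched curve $c$. The {\sl twisted Deligne--Mumford space} $\Mbar_{g,n}(\ell)$ is the complex orbifold whose charts are obtained by extracting the roots $z_c^{1/\ell(c)}$. Set
\[ t_c:=T_c^{\ell(c)},\qquad N:=\langle\, t_c : c \text{ a curve}\,\rangle,\qquad \Gamma:=\Mod/N. \]
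By van Kampen's theorem, $\Gamma$ is the orbifold fundamental group of $\Mbar_{g,n}(\ell)$. The problem we address is whether $\Mbar_{g,n}(\ell)$ is a classifying space for $\Gamma$ when the weights are large.

\medskip
\noindent{\bf Theorem A.} {\sl Suppose that $\ell(c)\geq 200(\xi+1)$ for every curve $c$. Then $\Mbar_{g,n}(\ell)$ is aspherical. More precisely, $\Mbar_{g,n}(\ell)=[Y/\Gamma]$, where $Y$ is a contractible complex manifold of dimension $\xi$ on which $\Gamma$ acts properly and cocompactly.}

\medskip
It follows that $H^*(\Gamma,\Q)\cong H^*(\Mbar_{g,n},\Q)$, and that $\Gamma$ is a rational Poincar\'e duality group of dimension $6g-6+2n$. It also follows that Looijenga's smooth Prym covers of $\Mbar_g$ are aspherical once the level is large. See Section~\ref{sec:app}.

\paragraph{Earlier work.}
These orbifolds carry the quantum representations of $\Mod$ as local systems. Eyssidieux--Funar~\cite{EF} studied their universal covers in connection with the Shafarevich conjecture, and Deroin--Eynard~\cite{DE} studied the Hodge theory of these local systems. Asphericity is classical for $\xi=1$. For $(g,n)=(0,5)$ it is a question about Hirzebruch's branched covers of the plane, which belong to the setting of Panov~\cite{Pan}. A few further cases are known to be ball quotients. We know of no earlier result that applies in all dimensions.

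On the group-theoretic side, Dahmani~\cite{Dah} described $N$ by commutation relations. Dahmani--Hagen--Sisto~\cite{DHS} and Behrstock--Hagen--Martin--Sisto~\cite{BHMS} showed that $\Gamma$ is acylindrically hyperbolic and hierarchically hyperbolic, respectively. These results concern constant weights that are multiples of a sufficiently large integer, and they do not address the higher homotopy groups of $\Mbar_{g,n}(\ell)$.

\paragraph{Feynman compactification of Teichm\"uller space.}
Our starting point is an idea of Tu~\cite{Tu}. He recovers the homology of $\Mbar_{g,n}$ from smooth curves by trivializing a circle action at every edge of every stable graph. He calls this the {\sl Feynman compactification}, and compares it with $\Mbar_{g,n}$ through a simplicial resolution due to Mondello~\cite{Mon}.

We carry out the same construction with spaces in place of chains, and on Teichm\"uller space. Stable graphs become multicurves, and the circles unwind to lines. The result is a contractible $\Mod$-space $\FT$, and the quotient $\FT/N$ will be homotopy equivalent to $Y$.

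The advantage of this model is that the edges can be treated a few at a time. Dividing by $t_c$ closes a line into a circle. That circle has already been trivialized, so the homotopy type does not change (Lemma~\ref{lem:circle}). To repeat this step we must adjoin the $t_c$ in an order that creates no unexpected relations. For a set $O$ of curves, let $A(O)$ be the right-angled Artin group generated by $O$, in which disjoint curves commute.

\medskip
\noindent{\bf Theorem B.} {\sl Under the hypothesis of Theorem A, the following hold.
\begin{enumerate}
\item The relations $t_at_ct_a^{-1}=t_{t_a(c)}$ give a presentation of $N$.
\item There are subgroups $1=N_0\subset N_1\subset\cdots$ with union $N$, and $N_k$-invariant sets of curves $O_k$, such that $c\mapsto t_c$ induces an isomorphism $A(O_k)\rtimes N_k\cong N_{k+1}$.
\item If an element of $N$ has a positive power which is a multitwist, then it is a product of powers of the $t_c$ along a multicurve.
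\end{enumerate}}

\begin{remark}
For sufficiently divisible constant weights, a presentation of this kind and a transfinite analogue of (2) are due to Dahmani~\cite{Dah}. Theorem B needs no divisibility and has an explicit bound. Our proof does not use the results of~\cite{Dah,DHS}, but it borrows several ideas. The growing subgroups $N_k$ are a form of the windmills of~\cite{DGO,Dah,CMM}. Lemma~\ref{lem:pingpong} follows the pattern of Koberda's ping-pong lemma~\cite{Kob}. Lemma~\ref{lem:behrstock} adapts Leininger's proof of Behrstock's inequality~\cite{Beh,Man}. The shortening argument in Proposition~\ref{prop:displacement} is modeled on the lifting arguments of~\cite{DHS}.
\end{remark}

\begin{remark}
We make no claim that the bound on $\ell$ is sharp, nor that $Y$ carries a metric of non-positive curvature.
\end{remark}

The main difficulty in Theorem B is that twists about curves disjoint from $b$ can combine to wind around $b$. The lantern relation is the simplest instance. We therefore replace the annular projection to $b$ by a finer graph, which also records the arcs on both sides of $b$, and we divide this graph by all the $t_c$ with $c$ disjoint from $b$. Those twists then act trivially. An induction on the surface shows that $t_b$ still has large displacement.

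\paragraph{Organization of the paper.}
Section~\ref{sec:feynman} constructs $\FT$ and relates it to $\Mbar_{g,n}(\ell)$. Section~\ref{sec:passages} introduces the projections. Section~\ref{sec:twist} proves the first two parts of Theorem B. Section~\ref{sec:proof} proves the third part and Theorem A. Section~\ref{sec:app} contains the applications.

\paragraph{Notations and Conventions.}
A {\sl curve} is an isotopy class of essential, non-peripheral simple closed curves. Two curves {\sl cross} if their geometric intersection number $i$ is positive. They are {\sl disjoint} if they are distinct and do not cross. A {\sl multicurve} is a possibly empty set of pairwise disjoint curves.

For a multicurve $\sigma$, we write $\Z^\sigma$ for the free abelian group generated by the $T_c$ with $c\in\sigma$, and $\Lambda_\sigma$ for the subgroup generated by the $t_c$ with $c\in\sigma$. Elements of the groups $\Z^\sigma$ are {\sl multitwists}. The {\sl support} of a multitwist is the set of curves with non-zero exponent. It is unchanged by passing to non-zero powers, and a multitwist fixes a curve exactly when that curve does not cross the support. A {\sl virtual multitwist} is a mapping class with a positive power that is a multitwist. This includes all elements of finite order.

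\section{Feynman compactification of Teichm\"uller space}\label{sec:feynman}

In this section we construct $\FT$, determine its fixed sets, and prove the lemma that allows us to close up circles.

\paragraph{Harvey's bordification.}
Let $\hT$ be the orbifold universal cover of the oriented real blowup of $\Mbar_{g,n}$ along its boundary. This is Harvey's bordification of Teichm\"uller space~\cite{Har}. It is a contractible manifold with corners on which $\Mod$ acts properly and cocompactly.

Its closed faces $\hT_\sigma$ are indexed by multicurves, with $\hT_\emptyset=\hT$ and $\hT_{\sigma'}\subset\hT_\sigma$ for $\sigma\subset\sigma'$. The group $\R^\sigma$ acts freely on $\hT_\sigma$ by changing the gluing angles, extending the action of $\Z^\sigma$. The quotient is the bordified Teichm\"uller space of the surface cut along $\sigma$. Consequently, for $\sigma\subset\sigma'$:
\begin{itemize}
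\item $\hT_{\sigma'}/\R^{\sigma}$ is a contractible manifold with corners;
\item the common stabilizer of $\sigma$ and $\sigma'$ acts on it properly modulo $\Z^\sigma$, so each point stabilizer contains $\Z^\sigma$ with finite index.
\end{itemize}

\paragraph{The space $\FT$.}
Let $\FT$ be the geometric realization of the semi-simplicial space whose space of $r$-simplices is
\[ \coprod_{\sigma_0\subsetneq\cdots\subsetneq\sigma_r}\hT_{\sigma_r}/\R^{\sigma_0}. \]
Omitting $\sigma_0$ gives a quotient map, omitting $\sigma_r$ gives an inclusion, and the other face maps are identities. These are the three kinds of boundary maps in Mondello's resolution as presented in~\cite[Section 3]{Tu}. For a multicurve $\sigma$, let $\FT_\sigma$ be the part of $\FT$ given by the chains with $\sigma\subset\sigma_0$.

Each piece can be triangulated equivariantly~\cite{Ill}, so $\FT$ has the equivariant homotopy type of a $\Mod$-CW complex. We use the equivariant Whitehead theorem~\cite{Luc}: a $G$-map between such spaces is a $G$-homotopy equivalence if it induces a weak equivalence on the fixed set of every subgroup.

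Call a subgroup $G\subset\Mod$ {\sl neat} if every virtual multitwist in $G$ is a multitwist. Subgroups of neat groups are neat.

\begin{Lemma}\label{lem:fixed}
Each $\FT_\sigma$ is contractible, and $\Z^\sigma$ acts trivially on it. If a neat group $Q$ has a fixed point in $\FT$, then $Q$ consists of multitwists, the union $\sigma$ of their supports is a multicurve, and $\FT^Q=\FT_\sigma$.
\end{Lemma}

\begin{proof}
All the pieces are contractible, so $\FT_\sigma$ is homotopy equivalent to the nerve of the poset of multicurves containing $\sigma$. This poset has a least element. The action of $\Z^\sigma$ is trivial on each piece.

Suppose $Q$ fixes a point interior to a simplex with chain $\sigma_0\subsetneq\cdots\subsetneq\sigma_r$. Then each element of $Q$ has a power in $\Z^{\sigma_0}$. By neatness it is a multitwist with support in $\sigma_0$. So the fixed points are exactly those with $\sigma\subset\sigma_0$.
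\end{proof}

\paragraph{Closing up circles.}

\begin{Lemma}\label{lem:circle}
Let $\tau$ be a multicurve and let $P\subset\Mod$ be a subgroup preserving $\tau$. If $G=\Lambda_\tau P$ is neat, then $\FT/P\to\FT/G$ is a homotopy equivalence.
\end{Lemma}

\begin{proof}
Let $Q\subset G$ have non-empty fixed set $\FT_\sigma$. The elements of $Q$ are multitwists preserving $\tau$, so $\sigma\cup\tau$ is a multicurve. The fixed set of $Q$ in $\FT_\tau$ is therefore $\FT_{\sigma\cup\tau}$, which is contractible. Hence $\FT_\tau\hookrightarrow\FT$ is a $G$-homotopy equivalence. Since $\Lambda_\tau$ acts trivially on $\FT_\tau$, we have $\FT_\tau/P=\FT_\tau/G$.
\end{proof}

\paragraph{Comparison with $\Mbar_{g,n}(\ell)$.}

\begin{Proposition}\label{prop:compare}
Assume statement {\rm (3)} of Theorem B. Then $\Mbar_{g,n}(\ell)=[Y/\Gamma]$ for a simply connected complex manifold $Y$ with a proper cocompact action of $\Gamma$, and $Y$ is homotopy equivalent to $\FT/N$.
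\end{Proposition}

\begin{proof}
By assumption, the stabilizer in $N$ of any point of $\hT_\sigma/\R^\sigma$ is $\Lambda_\sigma$. Let $\overline{\mathcal T}$ be the augmented Teichm\"uller space, obtained from $\hT$ by collapsing the $\R^\sigma$-orbits in every face. Put $Y=\overline{\mathcal T}/N$.

Consider a point of $\overline{\mathcal T}$ at which exactly $\sigma$ is pinched. It has a neighborhood $U$ that meets only its translates by the stabilizer of the point, and such that $U/\Z^\sigma$ is a plumbing chart. The image of $U$ in $Y$ is $U/\Lambda_\sigma$, the chart with coordinates $z_c^{1/\ell(c)}$. So $Y$ is a complex manifold, $\Gamma$ acts properly and cocompactly, and $[Y/\Gamma]=\Mbar_{g,n}(\ell)$.

The quotient of Teichm\"uller space by $N$ has fundamental group $N$ and is the complement of a divisor in $Y$. The generators $t_c$ are meridians of this divisor. Hence $Y$ is simply connected.

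The natural map $\FT/N\to Y$ is Mondello's resolution for this normal crossing divisor. It is a proper surjection between Euclidean neighborhood retracts. Its fiber over a point of the stratum of $\sigma$ is the homotopy colimit of the tori $(S^1)^{\sigma\setminus\sigma_0}$ over the subsets $\sigma_0\subset\sigma$. This is a compact polyhedron, and it is contractible because the terminal term is a point. A proper map of Euclidean neighborhood retracts with such fibers is a homotopy equivalence~\cite{Lac}.
\end{proof}

\section{Passages}\label{sec:passages}

In this section we attach a graph to each curve and prove four elementary estimates. For the sake of induction, $S$ now denotes any finite disjoint union of oriented hyperbolic surfaces of finite area. We write $\xi(S)$ for the number of curves in a pants decomposition. A weight $\ell$ on $S$ is only required to be invariant under Dehn twists.

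\paragraph{Lines and markings.}
A {\sl line} is a simple geodesic that is either closed or an {\sl arc} running from cusp to cusp. A {\sl system} is a finite set of lines with pairwise intersection numbers at most $1$. A single curve is a system.

A {\sl marking} is a system $\mu$ which crosses every curve, and such that for each $R$ only finitely many curves $c$ satisfy $i(c,\mu)\leq R$. Markings exist: take any ideal triangulation of each punctured component, and a chain of $2g$ curves on each closed component of genus $g$.

\paragraph{The graph $\cA_b$.}
Let $b$ be a curve. We work in the universal cover $\mathbb H$ of its component, with deck group $\pi$. A {\sl wall} is a lift of $b$ or a parabolic fixed point of $\pi$.

A lift $\tilde x$ of a line $x$ crossing $b$ meets walls in a linear order. A {\sl passage} of $x$ is a triple $p=(B_-,B,B_+)$ of consecutive walls, where $B$ is a lift of $b$. We identify a triple with its reverse. The {\sl segment} of $p$ is the open segment of $\tilde x$ between $B_-$ and $B_+$. The {\sl ends} of $p$ are the two closed intervals of $\partial\mathbb H$ cut off by $B_\pm$ on the side away from $B$. If $B_\pm$ is a parabolic point, the end is that point.

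Two passages are {\sl linked} if their four ends are pairwise disjoint and alternate around $\partial\mathbb H$. Put
\[ \lk(p,q):=\#\{\gamma\in\pi : p\text{ and }\gamma q\text{ are linked}\}. \]
Let $\cA_b$ be the graph whose vertices are the $\pi$-orbits of passages of lines, two vertices being adjacent when $\lk\leq 8$. Let $d_b$ be its path metric, which we allow to be infinite. All of this is defined by the order on $\partial\mathbb H$, so a mapping class $f$ induces an isomorphism $\cA_b\to\cA_{fb}$.

Let $H_b$ be the group generated by the $t_c$ with $c$ disjoint from $b$, and set
\[ D_b(p,q):=\min_{h\in H_b}d_b(p,hq). \]
For a system $x$ crossing $b$, let $\pi_b(x)\subset\cA_b$ be the set of passages of its lines. For two such systems, let $D_b(x,y)$ be the maximum of $D_b(p,q)$ over $p\in\pi_b(x)$ and $q\in\pi_b(y)$. This function is symmetric and satisfies the triangle inequality. For every product $f$ of Dehn twists,
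\begin{equation}\label{eq:invariance}
D_{fb}(fx,fy)=D_b(x,y),\qquad\text{and}\qquad D_b(x,hy)=D_b(x,y)\quad\text{for } h\in H_b.
\end{equation}

\paragraph{Linking numbers.}

\begin{Lemma}\label{lem:link}
Let $x,y$ be lines crossing $b$, and let $p$ be a passage of $x$. For $z\in y\cap b$, let $q_z$ be the passage of $y$ centered at $z$. Let $\nu(p,y)$ be the number of lifts of $y$ that cross the segment of $p$. Then
\[ \sum_{z\in y\cap b}\lk(p,q_z)\leq 2\nu(p,y)\leq 4\,i(x,y). \]
If $x$ and $y$ are arcs, then $\lk(p,q_z)\leq i(x,y)$. In particular, $\pi_b$ of a system has $d_b$-diameter at most $1$.
\end{Lemma}

\begin{proof}
Suppose passages on $\tilde x$ and $\tilde y$ are linked. The endpoints of each geodesic lie in the ends of its passage, so the two geodesics cross. Neither has an endpoint in an end of the other passage, so the crossing point lies in both segments.

A point of $\tilde y$ lies in the segments of at most two passages of $\tilde y$. This gives the first inequality. The segment of $p$ covers $x$ at most twice, which gives the second.

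If $x$ and $y$ are arcs, distinct $\gamma$ give disjoint lifts $\gamma\tilde y$, and $\tilde x$ projects injectively. So distinct $\gamma$ give distinct points of $x\cap y$.
\end{proof}

\begin{Lemma}\label{lem:behrstock}
Let $b$ and $c$ be crossing curves, and let $\mu$ be a marking.
\begin{enumerate}
\item If $D_b(\mu,c)>2$, then $D_c(\mu,b)\leq2$.
\item If $D_b(\mu,c)>2$, then $i(b,\mu)<i(c,\mu)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose $p\in\pi_b(\mu)$ and $q\in\pi_b(c)$ with $d_b(p,q)\geq3$.

(1) We have $\lk(p,q)\geq9$, so at least five lifts of $c$ cross the segment of $p$. Three consecutive ones lie in the same half of the segment, where the middle crossing with $b$ is counted in both halves. They form a passage $p'\in\pi_c(\mu)$ whose segment meets no lift of $b$. By Lemma~\ref{lem:link}, $\lk(p',q')=0$ for every $q'\in\pi_c(b)$. Since $\pi_c(\mu)$ has diameter at most $1$, we get $D_c(\mu,b)\leq2$.

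(2) The passage $q$ is at distance at least $2$ from every passage of $\mu$. Summing Lemma~\ref{lem:link} over the lines of $\mu$ gives $9\,i(b,\mu)\leq4\,i(c,\mu)$.
\end{proof}

\begin{Lemma}\label{lem:twist}
For $p\in\cA_b$ and $j\in\Z$, we have $d_b(p,T_b^jp)\geq|j|/9$.
\end{Lemma}

\begin{proof}
Fix a lift $B$ of $b$, a generator $\beta$ of its stabilizer, and labels $\pm$ for its two sides. Identify each component of $\partial\mathbb H\setminus\partial B$ with $\R$, so that $\beta$ acts as translation by $1$.

Represent each vertex $p$ by a passage with middle wall $B$. Let $u_\pm(p)$ be the least point of its end on the side $\pm$. Then $\tw(p):=u_+(p)-u_-(p)$ is well defined. A lift of $T_b$ sends $(B_-,B,B_+)$ to $(B_-,B,\beta^{\pm1}B_+)$, with a sign independent of $p$. Thus $|\tw(T_b^jp)-\tw(p)|=|j|$.

Ends lying on the same side of $B$ are equal or disjoint. So $p$ is linked with $\beta^kq$ whenever $k$ lies strictly between $u_-(p)-u_-(q)$ and $u_+(p)-u_+(q)$. Hence $\lk(p,q)\geq|\tw(p)-\tw(q)|-1$, and $\tw$ changes by at most $9$ along an edge.
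\end{proof}

\paragraph{Cutting along $b$.}
Let $S_b$ be the surface $S\setminus b$, with the two sides of $b$ regarded as cusps. Its curves are the curves of $S$ disjoint from $b$. They inherit a weight, and $\xi(S_b)=\xi(S)-1$.

A passage $(B_-,B,B_+)$ has two {\sl halves}, $(B_-,B)$ and $(B,B_+)$. They define arcs of $S_b$ that do not cross each other. Taking halves commutes with twists about curves of $S_b$, and $T_b$ does not change the halves.

\begin{Lemma}\label{lem:halves}
Let $p,q\in\cA_b$, and let $c$ be a curve of $S_b$.
\begin{enumerate}
\item If $\alpha$ is a half of $p$ and $\alpha'$ is a half of $q$, then $i(\alpha,\alpha')\leq\lk(p,q)$.
\item If neither half of $p$ crosses $c$, then $T_cp=p$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Fix the lift of $\alpha$ determined by $p$. It lies in a complementary region $R$ of the lifts of $b$. Each intersection point with $\alpha'$ gives a different $\gamma$ such that the walls of $\alpha$ and $\gamma\alpha'$ are four distinct walls alternating around $R$. Seen from $R$, the four ends of $p$ and $\gamma q$ lie behind these four walls, one behind each. So $p$ and $\gamma q$ are linked.

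(2) No lift of $c$ separates the three walls of $p$. Hence some lift of $T_c$ preserves each of them.
\end{proof}

\section{The twist subgroup}\label{sec:twist}

In this section we prove parts (1) and (2) of Theorem B. We first derive them from a lower bound on the displacement of the $t_b$. We then prove that bound by induction on $\xi(S)$.

Let $\widetilde N(S)$ be the abstract group with generators $t_c$ and relations $t_at_ct_a^{-1}=t_{t_a(c)}$. It acts on $S$ through the mapping classes of the same name, and $ft_cf^{-1}=t_{fc}$ for all $f\in\widetilde N(S)$. Generators of disjoint curves commute. Define
\[ L(S):=\inf\{D_b(p,t_b^jp) : b\text{ a curve},\ p\in\cA_b,\ j\neq0\}. \]
Until Proposition~\ref{prop:displacement} we assume that $L:=L(S)\geq37$, and we fix a marking $\mu$.

\paragraph{The filtration.}
We define subgroups $N_k\subset\widetilde N(S)$ and $N_k$-invariant sets of curves $W_k$, beginning with $N_0=1$ and $W_0=\emptyset$. Write $\Omega_k:=N_k\mu$, which is a set of markings. Let $O_k$ be the set of curves $c\notin W_k$ with the following property:
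\begin{equation}\label{eq:O}
\text{for every $b\notin W_k$ crossing $c$, there is $x\in\Omega_k$ with }D_b(x,c)\leq2.
\end{equation}
This set is $N_k$-invariant. Put
\[ N_{k+1}:=\langle N_k,\ t_c\ (c\in O_k)\rangle,\qquad W_{k+1}:=N_{k+1}\cdot(W_k\cup O_k). \]
Then $t_c\in N_k$ for all $c\in W_k$, and the natural map $A(O_k)\rtimes N_k\to N_{k+1}$ is onto. We will prove by induction on $k$ that
\begin{equation}\label{eq:hyp}
D_b(x,y)\leq12\qquad\text{for all }b\notin W_k\text{ and }x,y\in\Omega_k.
\end{equation}
For $k=0$ this follows from Lemma~\ref{lem:link}. Assume it for some $k$.

Recall that every element $w\in A(O_k)$ has a reduced expression $t_{c_1}^{j_1}\cdots t_{c_r}^{j_r}$, unique up to interchanging adjacent commuting syllables. We call $r$ the {\sl syllable length} of $w$. We say that $w$ {\sl starts with} $c$ if some reduced expression has $c_1=c$.

\begin{Lemma}\label{lem:pingpong}
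Let $w\in A(O_k)$, $c\in O_k$ and $x,y\in\Omega_k$. If $w$ starts with $c$, then $D_c(x,wy)\geq L-16$. Otherwise $D_c(x,wy)\leq16$.
\end{Lemma}

\begin{proof}
We induct on syllable length. The case $w=1$ is~\eqref{eq:hyp}.

Suppose $w$ starts with $c$. Write $w=t_c^jv$, where $v$ is shorter and does not start with $c$. Then
\[ D_c(x,wy)\geq D_c(x,t_c^jx)-D_c(t_c^jx,t_c^jvy)\geq L-16. \]

Now suppose $w\neq1$ does not start with $c$. Write $w=t_e^jv$, with $v$ shorter and $e\neq c$. If $e$ is disjoint from $c$, then $v$ does not start with $c$ either. By~\eqref{eq:invariance}, $D_c(x,wy)=D_c(x,vy)\leq16$.

If $e$ crosses $c$, then~\eqref{eq:O} and~\eqref{eq:hyp} give $D_e(x,c)\leq14$ and $D_c(x,e)\leq14$. We have just shown that $D_e(x,wy)\geq L-16$. Hence $D_e(wy,c)\geq L-30>2$. By Lemma~\ref{lem:behrstock}(1), $D_c(wy,e)\leq2$, and so $D_c(x,wy)\leq16$.
\end{proof}

For a reduced expression $w=t_{c_1}^{j_1}\cdots t_{c_r}^{j_r}$, let $w_i$ be the product of the first $i$ syllables, and put $e_i:=w_{i-1}c_i=w_ic_i$. Write $w=w_{i-1}t_{c_i}^{j_i}v$. Neither $w_{i-1}^{-1}$ nor $v$ starts with $c_i$. The lemma therefore gives, for $x,y\in\Omega_k$,
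\begin{equation}\label{eq:syllable}
D_{e_i}(x,wy)=D_{c_i}(w_{i-1}^{-1}x,\,t_{c_i}^{j_i}vy)\geq L-32\geq5.
\end{equation}

\begin{Lemma}
The estimate~\eqref{eq:hyp} holds for $k+1$.
\end{Lemma}

\begin{proof}
We first improve the bound for curves outside $O_k$. Let $a\notin W_k\cup O_k$. Since~\eqref{eq:O} fails for $a$, there is a curve $f$ crossing $a$ with $D_f(x,a)>2$ for every $x\in\Omega_k$. By Lemma~\ref{lem:behrstock}(1), $D_a(x,f)\leq2$ for every $x\in\Omega_k$. So $\Omega_k$ has $D_a$-diameter at most $4$.

Now let $b\notin W_{k+1}$. The set $W_{k+1}$ is $N_{k+1}$-invariant, and $\Omega_{k+1}=A(O_k)\Omega_k$. It is therefore enough to bound $D_b(x,wy)$ for $x,y\in\Omega_k$ and $w\in A(O_k)$. Use the notation above, and put $\Omega^i:=w_i\Omega_k=t_{e_i}^{j_i}\Omega^{i-1}$. No $e_i$ equals $b$, and $w_i^{-1}b\notin W_k\cup O_k$ for every $i$. Consequently:
\begin{itemize}
\item Each $\Omega^i$ has $D_b$-diameter at most $4$.
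\item If $e_i$ is disjoint from $b$, then $\Omega^{i-1}$ and $\Omega^i$ have the same projection to $\cA_b/H_b$.
\item If $e_i$ crosses $b$, then by~\eqref{eq:O} it is within $D_b$-distance $2$ of an element of $\Omega^{i-1}$, and also of an element of $\Omega^i$.
\end{itemize}
Consider the sequence consisting of $x$, then those $e_i$ that cross $b$ in their given order, and then $wy$. By the three statements, consecutive terms are at $D_b$-distance at most $8$.

For each $e_i$ in the sequence,~\eqref{eq:syllable} shows that $D_{e_i}(x,b)>2$ or $D_{e_i}(wy,b)>2$. By Lemma~\ref{lem:behrstock}(1), $e_i$ is then within $D_b$-distance $2$ of $x$ or of $wy$. So there are two consecutive terms such that the first is within $2$ of $x$ and the second is within $2$ of $wy$. Hence $D_b(x,wy)\leq2+8+2=12$.
\end{proof}

This completes the induction on $k$.

\begin{Proposition}\label{prop:structure}
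Assume $L=L(S)\geq37$, and let $\mu$ be any marking. Then:
\begin{enumerate}
\item $\widetilde N(S)=\bigcup_kN_k$, and $A(O_k)\rtimes N_k\to N_{k+1}$ is an isomorphism for each $k$.
\item $\widetilde N(S)$ embeds in the mapping class group.
\item There is a function from $\widetilde N(S)$ to a well-ordered set, called complexity, with the following property. For every $h\neq1$ there are a curve $c$ and an integer $j$ such that $D_c(\mu,h\mu)\geq L-16$ and $t_c^{-j}h$ has smaller complexity than $h$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $c$ minimize $i(c,\mu)$ among the curves outside $W_k$. If $b\notin W_k$ crosses $c$, then $D_b(\mu,c)\leq2$ by Lemma~\ref{lem:behrstock}(2). So $c\in O_k$. The sublevel sets of $i(\cdot,\mu)$ are finite, hence every curve lies in some $W_k$. Thus the $N_k$ exhaust $\widetilde N(S)$.

Let $h=wh'$ with $1\neq w\in A(O_k)$ and $h'\in N_k$. Let $t_c^j$ be the first syllable of a reduced expression of $w$. By Lemma~\ref{lem:pingpong}, $D_c(\mu,h\mu)\geq L-16>1$, so $h\mu\neq\mu$. This proves (1), and (2) follows by induction on $k$.

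For (3), give such an $h$ the complexity $(k,\text{syllable length of }w)$, ordered lexicographically, and give the identity the least value. Then $t_c^{-j}h$ has smaller complexity.
\end{proof}

\paragraph{The displacement bound.}

\begin{Proposition}\label{prop:displacement}
Suppose $\xi(S)\geq1$ and all weights are at least $\ell_0$. Put $\lambda:=\ell_0/9-18(\xi(S)-1)$. If $\lambda\geq37$, then $L(S)\geq\lambda$.
\end{Proposition}

\begin{proof}
We induct on $\xi(S)$. The group $\widetilde N(S_b)$ acts on $S$, with image $H_b$. If the statement fails, there are $b$, $p$, $j\neq0$, $h\in\widetilde N(S_b)$, and a path
\[ p=p_0,\ p_1,\ \ldots,\ p_m=h\,t_b^jp \]
in $\cA_b$ with $m<\lambda$. By Lemma~\ref{lem:twist}, $h\neq1$. In particular $\xi(S)\geq2$, and by induction $L(S_b)\geq\lambda+18$.

Choose a marking $\mu'$ of $S_b$ that contains both halves of $p$. Apply Proposition~\ref{prop:structure} to $S_b$ and $\mu'$. Keeping $b,p,j,m$ fixed, choose $h$ and the path so that $h$ has least complexity. We obtain a curve $c$ of $S_b$ and an integer $j'$ such that $t_c^{-j'}h$ has smaller complexity and
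\begin{equation}\label{eq:large}
D_c(\mu',h\mu')\geq\lambda+2,
\end{equation}
where $D_c$ is computed in $S_b$.

Suppose that each $p_s$ has a half $\alpha_s$ crossing $c$. Choose $q_s\in\pi_c(\alpha_s)$. By Lemmas~\ref{lem:link} and~\ref{lem:halves}(1),
\[ \lk(q_s,q_{s+1})\leq i(\alpha_s,\alpha_{s+1})\leq\lk(p_s,p_{s+1})\leq8. \]
Moreover $\alpha_0\in\mu'$ and $\alpha_m\in h\mu'$. So $D_c(\mu',h\mu')\leq m+2$, which contradicts~\eqref{eq:large}.

Hence some $p_s$ has no half crossing $c$. By Lemma~\ref{lem:halves}(2), $t_c$ fixes $p_s$. Apply $t_c^{-j'}$ to $p_s,\ldots,p_m$ and leave the earlier vertices alone. This gives a path of length $m$ from $p$ to $(t_c^{-j'}h)\,t_b^jp$, contradicting the choice of $h$.
\end{proof}

We return to the surface of type $(g,n)$. We may assume $\xi\geq1$. For $\ell_0=200(\xi+1)$ we have $\lambda>4\xi+40$. So Proposition~\ref{prop:structure} applies, and it proves parts (1) and (2) of Theorem B. From now on we identify $\widetilde N(S)$ with $N$.

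\section{Contractibility}\label{sec:proof}

In this section we finish the proof of Theorem B. We then deduce Theorem A by showing that passing from $N_k$ to $N_{k+1}$ does not change the homotopy type of the quotient of $\FT$.

\paragraph{The building of one stage.}
Let $\Delta_k$ be the realization of the poset of cosets $w\Lambda_\tau$, where $w\in A(O_k)$ and $\tau\subset O_k$ is a multicurve. This is the right-angled building of $A(O_k)$. With its standard cubical metric it is a complete CAT(0) space of dimension at most $\xi$~\cite{Dav}. Hence a group of automorphisms with bounded orbits fixes a vertex, and its fixed set is contractible.

The group $N_{k+1}=A(O_k)\rtimes N_k$ acts on $\Delta_k$ by
\[ (wh)\cdot w'\Lambda_\tau=w(hw'h^{-1})\Lambda_{h\tau}. \]
The cosets $\Lambda_\tau$ span a strict fundamental domain $K$ for $A(O_k)$. It is an $N_k$-invariant cone with apex $\Lambda_\emptyset$. Suppose a simplex of $K$ is given by $\tau_0\subsetneq\cdots\subsetneq\tau_r$, and has stabilizer $P$ in $N_k$. Then its stabilizer in $N_{k+1}$ is $\Lambda_{\tau_0}P$. Finally, $wh$ moves the apex by at most twice the syllable length of $w$.

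\begin{Lemma}\label{lem:elliptic}
Every virtual multitwist in $N_{k+1}$ has bounded orbits in $\Delta_k$.
\end{Lemma}

\begin{proof}
After passing to a power, we may consider $M\in N_{k+1}\cap\Lambda_\sigma$ for some multicurve $\sigma$. Write $M^s=wh$ with $w\in A(O_k)$ and $h\in N_k$. We bound the syllable length $r$ of $w$ independently of $s$.

The curves $e_1,\ldots,e_r$ of~\eqref{eq:syllable} are distinct. Indeed, suppose $e_i=e_{i'}$ with $i<i'$. Then $w_it_{c_i}w_i^{-1}=w_{i'-1}t_{c_{i'}}w_{i'-1}^{-1}$ in $A(O_k)$. Abelianizing gives $c_i=c_{i'}$, so the subword between these two syllables centralizes $t_{c_i}$. All its letters then commute with $t_{c_i}$~\cite{Ser}, and the expression is not reduced.

Each $e=e_i$ satisfies $D_e(\mu,M^s\mu)\geq5$. At most $\xi$ of these curves belong to $\sigma$. None is disjoint from every curve of $\sigma$, since in that case $M\in H_e$. If $e$ crosses some $c\in\sigma$, then
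\[ D_e(\mu,c)>2\qquad\text{or}\qquad D_{M^{-s}e}(\mu,c)=D_e(M^s\mu,c)>2. \]
By Lemma~\ref{lem:behrstock}(2), either $e$ or $M^{-s}e$ lies in the finite set $E$ of curves $a$ with $i(a,\mu)<\max_{c\in\sigma}i(c,\mu)$. Hence $r\leq\xi+2|E|$.
\end{proof}

\paragraph{Proof of Theorem B(3).}
We show by induction on $k$ that every virtual multitwist $f\in N_k$ lies in some $\Lambda_\sigma$. This is clear for $k=0$.

Let $f\in N_{k+1}$. By Lemma~\ref{lem:elliptic}, $f$ fixes a vertex of $\Delta_k$. After conjugation, $f=uh$, where $u\in\Lambda_\tau$ and $h\in N_k$ preserves $\tau$. Choose $r>0$ such that $f^r$ is a multitwist and $h^r$ fixes each curve of $\tau$. Then $f^r=u'h^r$ with $u'\in\Lambda_\tau$.

The multitwist $f^r$ fixes the curves of $\tau$, so its support does not cross $\tau$. Thus $h^r$ is a multitwist. By induction $h\in\Lambda_{\tau'}$, where $\tau'$ is the support of $h$. Since $h^r$ fixes the curves of $\tau$, the union $\tau\cup\tau'$ is a multicurve, and $f\in\Lambda_{\tau\cup\tau'}$. \qed

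\medskip
In particular $N$ is neat, so all the results of Section~\ref{sec:feynman} apply.

\paragraph{One stage of the quotient.}

\begin{Proposition}\label{prop:stage}
The map $\FT/N_k\to\FT/N_{k+1}$ is a homotopy equivalence.
\end{Proposition}

\begin{proof}
Consider the commutative square
\[
\begin{array}{ccc}
(\FT\times K)/N_k&\longrightarrow&(\FT\times\Delta_k)/N_{k+1}\\[2pt]
\big\downarrow&&\big\downarrow\\[2pt]
\FT/N_k&\longrightarrow&\FT/N_{k+1}.
\end{array}
\]
The left map is a homotopy equivalence, because $K$ contracts $N_k$-equivariantly to its apex.

For the right map, let $Q\subset N_{k+1}$ have a fixed point in $\FT$. By Lemma~\ref{lem:fixed}, $Q$ is a finitely generated abelian group of multitwists. By Lemma~\ref{lem:elliptic} it has bounded orbits in $\Delta_k$, so $\Delta_k^Q$ is contractible. Hence $\FT\times\Delta_k\to\FT$ is an $N_{k+1}$-homotopy equivalence.

The top map lies over $K/N_k=\Delta_k/N_{k+1}$. Both of its spaces are built by attaching one piece for each $N_k$-orbit of simplices of $K$. For an $r$-simplex $\tau_0\subsetneq\cdots\subsetneq\tau_r$ with stabilizer $P\subset N_k$, the map of pieces is the product of an $r$-simplex with
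\[ \FT/P\longrightarrow\FT/\Lambda_{\tau_0}P. \]
This is a homotopy equivalence by Lemma~\ref{lem:circle}. By the gluing lemma and induction on skeleta, the top map is a homotopy equivalence. So is the bottom map.
\end{proof}

\paragraph{Proof of Theorem A.}
Let $X$ be an $N$-CW complex that is $N$-homotopy equivalent to $\FT$. By Lemma~\ref{lem:fixed}, $X=X/N_0$ is contractible. By Proposition~\ref{prop:stage}, so is every $X/N_k$.

The cellular chain complex of $X/N$ is the direct limit of those of the $X/N_k$. Hence $X/N$ is acyclic. By Proposition~\ref{prop:compare}, $X/N$ is homotopy equivalent to the simply connected manifold $Y$. Therefore $Y$ is contractible. \qed

\section{Applications}\label{sec:app}

In this section we draw two consequences of Theorem A.

\paragraph{Group cohomology.}

\begin{Corollary}
Suppose $\ell(c)\geq200(\xi+1)$ for all $c$. For every $\Gamma$-module $V$, the orbifold cohomology $H^*(\Mbar_{g,n}(\ell),V)$ equals $H^*(\Gamma,V)$. In particular,
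\[ H^*(\Gamma,\Q)\cong H^*(\Mbar_{g,n},\Q) \]
as graded rings. Moreover, $\Gamma$ is a Poincar\'e duality group over $\Q$ of dimension $6g-6+2n$.
\end{Corollary}

\begin{proof}
Since $Y$ is contractible, the Borel construction of its $\Gamma$-action is a $K(\Gamma,1)$. The stabilizers are finite, so its rational cohomology is that of $Y/\Gamma$. This quotient is the coarse space of $\Mbar_{g,n}$.

The action is cocompact, so $\Gamma$ is of type $FP$ over $\Q$, and $H^*(\Gamma,\Q\Gamma)=H^*_c(Y,\Q)$. The latter is one-dimensional and concentrated in degree $2\xi$.
\end{proof}

Thus the rational cohomology of $\Gamma$ does not depend on the weights in this range. By~\cite[Theorem B]{Tu}, the rational homology of $\Gamma$ is computed by the Feynman compactification of the framed surface operad.

\paragraph{Aspherical projective covers.}
Let $G\subset\Mod$ be a normal subgroup of finite index, and let $\ell(c)$ be the order of $T_c$ in $\Mod/G$. Call $G$ a {\sl smooth level} if, for every multicurve $\sigma$, the stabilizer in $G$ of each point of $\hT_\sigma/\R^\sigma$ is $\Lambda_\sigma$. For $g\geq2$ and $n=0$, Looijenga's Prym level subgroups of even level $m\geq6$ are smooth levels, and their weights tend to infinity with $m$~\cite{Loo}.

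\begin{Corollary}
Let $G$ be a smooth level whose weights are all at least $200(\xi+1)$. Then the associated finite branched cover of $\Mbar_{g,n}$ is a smooth projective variety which is a $K(G/N,1)$. In particular, for every $g\geq2$, the space $\Mbar_g$ has a finite Galois branched cover, unramified over the orbifold $M_g$, that is smooth, projective and aspherical.
\end{Corollary}

\begin{proof}
We have $N\subset G$, and the definition of a smooth level says that $G/N$ acts freely on $Y$. The quotient $Y/(G/N)$ is the cover in question. It is a compact complex manifold with contractible universal cover. It is finite over the projective coarse space of $\Mbar_{g,n}$, hence projective.
\end{proof}

\end{document}
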